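# Low-Regularity Local Well-Posedness for the Einstein–Euler System

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Einstein–Euler system in three space dimensions, without symmetry, for any equation of state whose sound speed lies strictly between zero and the speed of light. We prove local well-posedness in wave coordinates when the metric and the fluid both belong to $H^s$ with $s>13/6$, provided that the vorticity and the entropy gradient are Hölder continuous. To our knowledge, this is the first such result below the classical exponent $5/2$. We also prove that, without the Hölder bound, norm inflation occurs for every $3/2<s<5/2$. Thus $5/2$ is the exact threshold for unrestricted Sobolev data. The proof builds on an idea used by An–Chen–Yu for elastic waves: the characteristic cones of a faster wave are spacelike for the slower waves. Here the resulting coercive flux separates gravitational waves from the fluid without loss of derivatives, and a div-curl splitting then separates sound from vorticity.

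## 1. Introduction

A self-gravitating perfect fluid is described by a Lorentzian metric $g$, a unit timelike velocity $u$, the enthalpy per particle $\mathcal H>0$ and the entropy per particle $S$. With $\mathbf D$ denoting the connection of $g$, these solve a quasilinear system with three characteristic speeds:

$$\mathrm{Ric}_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}=\mathbf T_{\alpha\beta}:=n\mathcal H u_\alpha u_\beta+pg_{\alpha\beta},\tag{1.1}$$

$$\mathbf D^\alpha\mathbf T_{\alpha\beta}=0,\qquad \mathbf D_\alpha(nu^\alpha)=0,\qquad u^\alpha\partial_\alpha S=0.\tag{1.2}$$

The pressure $p=p(\mathcal H,S)$ is a given smooth function on an open set $\mathcal O$. The particle density $n$ and the temperature $\theta$ are defined by $dp=n\,d\mathcal H-n\theta\,dS$. We assume that on $\mathcal O$

$$n>0,\qquad 0<c^2:=\frac{n}{\mathcal H\,\partial_{\mathcal H}n}<1,\tag{1.3}$$

where $c>0$ is the speed of sound. Barotropic fluids are included.

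### 1.1 Main Results

We work on $[0,T]\times\mathbb T^3$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. We write $\nabla$ for spatial and $\partial$ for spacetime coordinate derivatives. Our unknowns are

$$w_\alpha:=\mathcal Hu_\alpha,\qquad U:=(w,S),\qquad \Psi:=(g,U).$$

The *region of hyperbolicity* $\mathcal R\subset\mathbb R^{15}$ is the set of states for which $g$ is Lorentzian, $(g_{ij})$ is positive definite, $w$ is timelike with $w^0>0$, and $(\mathcal H,S)\in\mathcal O$. We set

$$\Psi[t]:=(g,\partial_tg,U)(t),\qquad \mathcal X^s:=H^s\times H^{s-1}\times H^s,\qquad Z:=(\operatorname{curl}\vec w,\nabla S),$$

where $\vec w=(w_1,w_2,w_3)$. Thus $Z$ consists of the vorticity and the entropy gradient.

The wave coordinate condition is $\Gamma_\alpha:=g_{\alpha\beta}g^{\mu\nu}\Gamma^\beta_{\mu\nu}=0$. The *reduced system* consists of (1.2) and

$$\mathrm{Ric}_{\alpha\beta}-\mathbf D_{(\alpha}\Gamma_{\beta)}=\mathbf T_{\alpha\beta}-\tfrac12g_{\alpha\beta}\operatorname{tr}_g\mathbf T,\tag{1.4}$$

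where $\Gamma_\alpha$ is treated as a one-form. The *constraints* are the components $(\cdot)^0{}_\beta$ of (1.1).

**Theorem 1.1 (Main theorem).** *Let $s>13/6$, $0<\delta<\min\{s-\frac{13}6,\frac12\}$ and $M>0$, and let $\mathcal K_0\subset\mathcal R$ be compact. There are $T,C>0$ with the following property. Suppose that*

1. *$\|\Psi[0]\|_{\mathcal X^s}+\|Z(0)\|_{C^\delta}\le M$;*
2. *$\Psi(0,\cdot)$ takes values in $\mathcal K_0$.*

*Then the reduced system has an $\mathcal R$-valued solution with $\Psi[\cdot]\in C([0,T];\mathcal X^s)$, and*

$$\|\Psi[\cdot]\|_{L^\infty_t\mathcal X^s}+\|Z\|_{L^\infty_tC^\delta_x}+\|\partial\Psi\|_{L^2_tC^\delta_x}\le C.\tag{1.5}$$

*It is unique among $\mathcal R$-valued solutions with $\Psi[\cdot]\in C_t\mathcal X^s$ and $\partial\Psi\in L^2_tL^\infty_x$. On the above set of data, the solution map is continuous from $\mathcal X^s$ to $C_t\mathcal X^s$.*

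*If the data satisfy the constraints and $\Gamma_\alpha=0$ on $\mathbb T^3$, then the solution satisfies (1.1) and $\Gamma_\alpha=0$. If they do so only on an open set $\Omega$, the same conclusion holds where $\operatorname{dist}(x,\mathbb T^3\setminus\Omega)>Ct$.*

For $s>5/2$, the Hölder bound with small $\delta$ follows from Sobolev embedding. Below $5/2$ it cannot be omitted. To state this, fix $(\mathcal H_*,S_*)\in\mathcal O$ with energy density $\rho_*=n_*\mathcal H_*-p_*>0$. Let $\Psi_*(t)$ be the Friedmann solution in wave coordinates with the following data: $g$ is the Minkowski metric, the fluid is at rest in this state, and the second fundamental form is $k_{ij}=-\kappa_*\delta_{ij}$, where $3\kappa_*^2=\rho_*$.

**Theorem 1.2 (Norm inflation without the Hölder bound).** *Let $3/2<s<5/2$ and $\sigma>0$. There is a smooth solution of (1.1)–(1.2) in wave coordinates on $[0,t_1]\times\mathbb T^3$, with $t_1\le\sigma$ and constant entropy, such that*

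$$\|\Psi[0]-\Psi_*[0]\|_{\mathcal X^s}\le\sigma,\qquad \|\vec w(t_1)\|_{H^s}\ge\sigma^{-1}.$$

**Remark 1.3 (Geometric data).** Let $(\bar g,k)\in H^s\times H^{s-1}$ and $(\vec w,\mathcal H,S)\in H^s$ solve the constraints, with $Z\in C^\delta$. As usual, unit lapse, zero shift and the condition $\Gamma_\alpha=0$ then determine data for Theorem 1.1. Data on any three-manifold can be cut off to a constant outside a small ball. The last statement of the theorem therefore gives a local development near each point.

Rough solutions of the constraints exist. Prescribe a metric $\bar g_0$ and fluid data, both $H^s$-close to the Friedmann data and invariant under pullback by $x\mapsto-x$. Seek $\bar g=\phi^4\bar g_0$ and $k=-\kappa\bar g+LX$. Here $L$ is the flat conformal Killing operator, $\phi$ is even with mean one, $\kappa$ is constant and $X$ is odd. At the Friedmann data, the linearized constraint map is

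$$(\dot\phi,\dot\kappa,\dot X)\mapsto(-8\Delta\dot\phi+12\kappa_*\dot\kappa,\ \operatorname{div}L\dot X).$$

It is an isomorphism onto $H^{s-2}_{\rm even}\times H^{s-2}_{\rm odd}$, so the implicit function theorem applies. In particular, for $s\le5/2$ neither the initial metric nor the initial fluid need be Lipschitz.

**Remark 1.4.** We do not claim that $13/6$ is optimal under the Hölder assumption. We also do not treat the endpoint $s=5/2$ in Theorem 1.2.

### 1.2 History of Previous Results for the Einstein–Euler System

Local existence goes back to Choquet-Bruhat [CB] and Lichnerowicz [Li], whose formulation in terms of $w$ and its vorticity we use. Rendall [R] treated a class of fluid bodies by a symmetric hyperbolic reduction. Brauer–Karp [BK], working in weighted spaces, reached the exponent $s>5/2$ that Hughes–Kato–Marsden [HKM] had obtained in vacuum. Rougher solutions are known under symmetry; see, for instance, Le Floch–LeFloch [LL]. We know of no earlier result below $5/2$ without symmetry under (1.3).

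### 1.3 History of Previous Low-Regularity Results for Related Systems

For quasilinear wave equations with one metric in three dimensions, Bahouri–Chemin [BC] and Tataru [T] went below $5/2$ by means of Strichartz estimates. The exponent $13/6$ originates in [T]. Klainerman–Rodnianski [KR] reached $s>2$ for the Einstein vacuum equations, and Smith–Tataru [ST] did so for general equations. In wave coordinates this is sharp [EL]. In another gauge, the vacuum problem was solved at the level of $L^2$ curvature in [KRS].

Rough compressible flows with vorticity were constructed by Disconzi–Luo–Mazzone–Speck [DLMS], Wang [W] and Andersson–Zhang [AZ]. Yu [Y] and Zhang [Zh] treated relativistic fluids on the fixed Minkowski background. These works allow sound waves in $H^{2+}$, and at that level they require vorticity in $H^2$ or better. An–Chen–Yu [ACY] treated two distinct wave cones, for admissible harmonic elastic materials. There the slower wave evolves independently and carries one extra derivative.

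### 1.4 Proof Strategy and New Difficulties

We take two ideas from [ACY]. The first is that the faster cones are spacelike for the slower waves, so that the flux of the slower waves is coercive. This property was used earlier by Speck [Sp] to study shock formation. The second is to split off a curl-part and to control it by its own equation.

**Difficulties in the energy estimates.** The Euler equations contain $\partial g$ as a source. A direct $H^s$ estimate for the fluid would therefore require $g\in H^{s+1}$. However, coercivity of the flux makes the fluid symbol invertible at every $g$-null covector. The fluid motion forced by a gravitational wave can then be included in the gravitational mode itself, and no derivative is lost. A related nonresonance effect appears in the Vlasov–Maxwell system [BGP].

**Difficulties in the Strichartz estimates.** The acoustic metric depends on gravitational waves, vorticity and entropy, and none of these solves the acoustic wave equation. We therefore use the estimates of [T], which require no equation for the metric.

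**Difficulties from the non-dispersive part.** Three fluid modes do not disperse. We show that they are determined by $Z$ alone, whose transport equation contains no second derivatives of $g$.

### 1.5 Paper Outline

- Section 2 establishes the flux inequality and the decoupling.
- Section 3 fixes the parameters and the bootstrap assumptions.
- Sections 4–6 derive the frequency-projected equations, the energy estimates and the Strichartz estimates.
- Sections 7 and 8 prove Theorems 1.1 and 1.2.

### 1.6 Notations

Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. Repeated indices are summed. The symbol $\mathrm f$ denotes a smooth function that may change from line to line. Since $\Psi$ stays in a compact subset of $\mathcal R$, we may take such functions to be compactly supported on $\mathbb R^{15}$. We set

$$b(t):=1+\|\partial\Psi(t)\|_{L^\infty},\qquad b_\delta(t):=1+\|\partial\Psi(t)\|_{C^\delta}.$$

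## 2. A Geometric Formulation of the Einstein–Euler System

### 2.1 The Equations under Study

The inverse acoustic metric is

$$h^{\alpha\beta}:=g^{\alpha\beta}-(c^{-2}-1)u^\alpha u^\beta.$$

It is Lorentzian, and $h^{00}<g^{00}<0$ on $\mathcal R$.

**Proposition 2.1.** *The equations (1.2) are equivalent to*

$$h^{\alpha\beta}\mathbf D_\alpha w_\beta=0,\qquad u^\alpha(\partial_\alpha w_j-\partial_jw_\alpha)=\theta\partial_jS,\qquad u^\alpha\partial_\alpha S=0.\tag{2.1}$$

*With $v^j:=u^j/u^0$, smooth solutions satisfy*

$$(\partial_t+v\cdot\nabla)Z=\mathrm f(\Psi)\cdot\nabla\Psi\cdot Z.\tag{2.2}$$

*Proof of Proposition 2.1.* We have $\partial_\alpha\mathcal H=-u^\beta\mathbf D_\alpha w_\beta$. If $u^\alpha\partial_\alpha S=0$, it follows that

$$\mathbf D_\alpha(nu^\alpha)=\frac n{\mathcal H}h^{\alpha\beta}\mathbf D_\alpha w_\beta,$$

$$\mathbf D^\alpha\mathbf T_{\alpha\beta}=w_\beta\mathbf D_\alpha(nu^\alpha)+n\{u^\alpha(\partial_\alpha w_\beta-\partial_\beta w_\alpha)-\theta\partial_\beta S\}.$$

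The one-form in braces annihilates $u$, so it vanishes when its spatial components do. This proves the equivalence.

Put $\omega=\operatorname{curl}\vec w$. The second equation in (2.1) reads $\partial_t\vec w=\nabla w_0+v\times\omega+(\theta/u^0)\nabla S$. Its curl is

$$(\partial_t+v\cdot\nabla)\omega=\omega\cdot\nabla v-\omega\operatorname{div}v+\nabla(\theta/u^0)\times\nabla S.$$

Also $(\partial_t+v\cdot\nabla)\partial_jS=-\partial_jv\cdot\nabla S$. These two equations give (2.2). ∎

Solving (1.4) and (2.1) for the highest time derivatives, we obtain

$$\partial_t^2g=a^{j\alpha}\partial_j\partial_\alpha g+\mathrm f(g)\cdot\partial g\cdot\partial g+\mathrm f(\Psi),\tag{2.3}$$

$$\partial_tU=A^j(\Psi)\partial_jU+B^\alpha(\Psi)\partial_\alpha g.\tag{2.4}$$

Here

$$a^{j0}=-2g^{j0}/g^{00},\qquad a^{jl}=-g^{jl}/g^{00}.\tag{2.5}$$

We also use the coefficients (2.5) with $h$ in place of $g$. In both cases the matrix $a^{jl}+\frac14a^{j0}a^{l0}$ is positive definite.

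### 2.2 Fluid Fluxes along Light Cones

The fluid equations can also be written as

$$\frac{u^\alpha\partial_\alpha p}{n\mathcal Hc^2}+\mathbf D_\alpha u^\alpha=0,\qquad n\mathcal Hu^\alpha\mathbf D_\alpha u_\beta+(\delta^\alpha_\beta+u^\alpha u_\beta)\partial_\alpha p=0,\qquad u^\alpha\partial_\alpha S=0.\tag{2.6}$$

At fixed $g$, variations $\dot U$ correspond bijectively to variations $(\dot p,\dot u,\dot S)$ with $\dot u\perp u$. Pairing (2.6) with such a variation gives

$$J^\alpha(\Psi)\partial_\alpha U=\mathrm f(\Psi)\cdot\partial g,\tag{2.7}$$

where the symmetric matrices $J^\alpha$ are defined by

$$\dot U^TJ^\alpha\dot U=u^\alpha\mathcal Q+2\dot p\,\dot u^\alpha,\qquad \mathcal Q:=\frac{\dot p^2}{n\mathcal Hc^2}+n\mathcal H|\dot u|_g^2+\dot S^2.$$

**Lemma 2.2 (Coerciveness of the flux).** *Let $\zeta$ be a $g$-causal covector with $u^\alpha\zeta_\alpha>0$. Then*

$$\dot U^TJ^\alpha\zeta_\alpha\dot U\ge(1-c)(u^\alpha\zeta_\alpha)\mathcal Q.$$

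*Proof of Lemma 2.2.* The Cauchy–Schwarz inequality on $u^\perp$ gives

$$|\dot u^\alpha\zeta_\alpha|^2\le|\dot u|_g^2\,(g^{\alpha\beta}+u^\alpha u^\beta)\zeta_\alpha\zeta_\beta\le|\dot u|_g^2(u^\alpha\zeta_\alpha)^2.$$

Moreover, $2|\dot p||\dot u|_g\le c\mathcal Q$. ∎

Taking $\zeta=dt$ shows that $J^0>0$, and hence $A^j=-(J^0)^{-1}J^j$. The reduced system is therefore symmetrizable hyperbolic in $(g,\partial g,U)$. By the classical theory [Ma, Chapter 2], smooth data have a smooth local solution. It continues as long as $\Psi$ stays in a compact subset of $\mathcal R$ and $(g,\partial g,U)$ stays bounded in $C^1$.

### 2.3 Decoupling of the Three Speeds

For $\xi\in\mathbb R^3\setminus\{0\}$, write $A(\xi)=A^j\xi_j$. On vectors $Y=(Y^1,Y^2,\dot U)\in\mathbb C^{10}\times\mathbb C^{10}\times\mathbb C^5$, define

$$\mathbb A(\Psi,\xi)Y:=\big(Y^2,\ \ a^{j0}\xi_jY^2+a^{jl}\xi_j\xi_lY^1,\ \ A(\xi)\dot U+B^0Y^2+B^j\xi_jY^1\big),$$

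$$\mathfrak z(\xi)Y:=(\xi\times\dot{\vec w},\ \xi\dot S).$$

The matrix $\mathbb A$ is the symbol of (2.3)–(2.4), with the source $B^\alpha\partial_\alpha g$ counted as a principal term.

**Proposition 2.3 (Decoupling).** *The matrix $\mathbb A$ is diagonalizable and has five distinct real eigenvalues. With $\zeta=(\tau,\xi)$, they are:*

- *the roots $\tau_{\pm2}$ of $g^{\alpha\beta}\zeta_\alpha\zeta_\beta=0$, each of multiplicity $10$;*
- *the roots $\tau_{\pm1}$ of $h^{\alpha\beta}\zeta_\alpha\zeta_\beta=0$, each of multiplicity $1$;*
- *$\tau_0=-v\cdot\xi$, of multiplicity $3$.*

*The eigenprojections $\Pi_m$ are smooth on $\mathcal R\times(\mathbb R^3\setminus\{0\})$, and*

$$\Pi_0=|\xi|^{-2}\,\Pi_0\,\mathfrak z^*\mathfrak z.\tag{2.8}$$

*Proof of Proposition 2.3.* Let $Y$ be an eigenvector of $\mathbb A$ with eigenvalue $\tau\ne\tau_0$, so that $u^\alpha\zeta_\alpha\neq0$. The last two equations of (2.1) contain no derivative of $g$. Their symbols give

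$$\dot S=0,\qquad (u^\alpha\zeta_\alpha)\dot w_j=(u^\alpha\dot w_\alpha)\xi_j.$$

Contracting with $u^j$ gives the same relation for $\dot w_0$ and $\tau$. Hence

$$\dot S=0\quad\text{and}\quad\dot w\text{ is a multiple of }\zeta.\tag{2.9}$$

The matrix $\mathbb A$ is block triangular. Its upper block consists of ten copies of a $2\times2$ matrix with the distinct eigenvalues $\tau_{\pm2}$.

Its lower block $A(\xi)$ is symmetrizable, hence diagonalizable. By (2.9) and the first equation of (2.1), any eigenvalue of $A(\xi)$ other than $\tau_0$ equals $\tau_1$ or $\tau_{-1}$ and is simple. Conversely, both $\tau_{\pm1}$ occur, with eigenvectors $\dot U=(\zeta,0)$. They differ from $\tau_0$, because $u^\alpha\zeta_\alpha=0$ implies $h^{\alpha\beta}\zeta_\alpha\zeta_\beta>0$. Thus $\tau_0$ has multiplicity $3$.

By Lemma 2.2, the matrix $\tau-A(\xi)=(J^0)^{-1}J^\alpha\zeta_\alpha$ is invertible for $\tau=\tau_{\pm2}$. The two blocks therefore have disjoint spectra, and $\mathbb A$ is diagonalizable. The projections

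$$\Pi_m=\prod_{m'\ne m}\frac{\mathbb A-\tau_{m'}}{\tau_m-\tau_{m'}}$$

are smooth.

Finally, (2.9) gives $\ker\Pi_0\subset\ker\mathfrak z$. Both spaces have dimension $22$, so they coincide. Since $|\xi|^{-2}\mathfrak z^*\mathfrak z$ is the orthogonal projection onto $(\ker\mathfrak z)^\perp$, we obtain (2.8). ∎

## 3. Littlewood–Paley Projections, Parameters and Bootstrap Assumptions

### 3.1 Littlewood–Paley Projections and Norms

Let $1=\sum_\lambda P_\lambda$, with $\lambda\in\{1,2,4,\dots\}$, be a smooth dyadic decomposition. For $\lambda>1$, the symbol of $P_\lambda$ is supported in $\lambda/2\le|\xi|\le2\lambda$. Define

$$Y_\lambda:=\big(P_\lambda g,\ (i\lambda)^{-1}P_\lambda\partial_tg,\ P_\lambda U\big),\qquad y_\lambda:=\|Y_\lambda\|_{L^2_x}.$$

Then $\|\Psi[t]\|_{\mathcal X^s}\approx\|\lambda^sy_\lambda\|_{\ell^2}$.

### 3.2 Choice of Parameters

Fix an integer $N\ge s+3$ and an exponent $2<q<\infty$ with

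$$\frac52-\frac2{3q}+\delta<s.\tag{3.1}$$

This is possible because $\frac{13}6+\delta<s$. We call a weight $(\varpi_\lambda)$ *admissible* if $\varpi_1=1$ and $2^s\le\varpi_{2\lambda}/\varpi_\lambda\le2^{N-1}$. Set

$$e_\lambda:=\sum_\mu\min\{(\mu/\lambda)^2,(\mu/\lambda)^N\}\,y_\mu.$$

Since $s>2$, Schur's test gives, uniformly over admissible weights,

$$\|\varpi_\lambda e_\lambda\|_{\ell^2}\lesssim\|\varpi_\lambda y_\lambda\|_{\ell^2}.\tag{3.2}$$

### 3.3 Bootstrap Assumptions

Fix a compact neighborhood $\mathcal K\subset\mathcal R$ of $\mathcal K_0$. In Sections 4–6, unless stated otherwise, $\Psi$ is a smooth solution of the reduced system on $[0,T_*]$ with data as in Theorem 1.1. We assume that

$$\Psi\in\mathcal K,\qquad\int_0^{T_*}b_\delta^2\,dt\le1.\tag{3.3}$$

Implicit constants depend only on the equation of state, $\mathcal K$, $M$ and the fixed exponents.

## 4. Preliminary Estimates and Frequency-Projected Equations

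Let $\mathfrak a(\Psi,\xi)$ be a smooth matrix function, supported in a fixed annulus in $\xi$. Let $\check{\mathfrak a}$ be its inverse Fourier transform in $\xi$. At frequency $\lambda$, define

$$\mathrm{Op}(\mathfrak a)\varphi(x):=\int_{\mathbb R^3}\check{\mathfrak a}(\Psi(t,x),z)\,\varphi(x-z/\lambda)\,dz.$$

This is the left quantization of $\mathfrak a(\Psi(t,x),\xi/\lambda)$.

**Lemma 4.1 (Symbolic calculus).** *The operator $\mathrm{Op}(\mathfrak a)$ is bounded on $L^2$ and on $L^\infty$, uniformly in $\lambda$. In the operator norm on $L^2$,*

$$\lambda\|\mathrm{Op}(\mathfrak a)\mathrm{Op}(\mathfrak a')-\mathrm{Op}(\mathfrak a\mathfrak a')\|+\lambda\|\mathrm{Op}(\mathfrak a)^*-\mathrm{Op}(\mathfrak a^*)\|+\|[\partial_t,\mathrm{Op}(\mathfrak a)]\|\lesssim b.$$

*Proof of Lemma 4.1.* The kernel $\check{\mathfrak a}$ and its $\Psi$-derivative are $O(\langle z\rangle^{-10})$. This gives the boundedness and the commutator estimate. It also gives

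$$|\check{\mathfrak a}(\Psi(x),z)-\check{\mathfrak a}(\Psi(x'),z)|\lesssim b\,|x-x'|\,\langle z\rangle^{-10}.$$

In the kernels of the composition and of the adjoint, replace the value of $\Psi$ at the integration point by $\Psi(x)$. The results are $\mathrm{Op}(\mathfrak a\mathfrak a')$ and $\mathrm{Op}(\mathfrak a^*)$. The errors are dominated by convolution kernels of mass $O(b/\lambda)$. ∎

Fix a real $\chi\in C_c^\infty(\mathbb R^3\setminus\{0\})$ that equals $1$ on $\frac12\le|\xi|\le2$.

**Lemma 4.2 (Frequency-projected equations).** *For $\lambda\ge16$,*

$$\partial_tY_\lambda=i\lambda\,\mathrm{Op}(\chi\mathbb A)Y_\lambda+F_\lambda,\qquad\|F_\lambda\|_{L^2}\lesssim b^2e_\lambda.\tag{4.1}$$

*For $\lambda<16$, we have $\|\partial_tY_\lambda\|_{L^2}\lesssim b^2$.*

*Proof of Lemma 4.2.* Applying $P_\lambda$ to (2.3)–(2.4) gives the equation in (4.1). With $\mathrm f=\mathrm f(\Psi)$, the remainder $F_\lambda$ consists of the terms

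$$[P_\lambda,\mathrm f](\nabla U,\partial g),\qquad\lambda^{-1}[P_\lambda,\mathrm f]\nabla\partial g,\qquad\lambda^{-1}P_\lambda(\mathrm f\cdot\partial g\cdot\partial g+\mathrm f).\tag{4.2}$$

Write $\varphi^{\rm lo}=P_{\le\lambda/16}\varphi$ and $\varphi^{\rm hi}=\varphi-\varphi^{\rm lo}$. Moser's inequality yields

$$\|\mathrm f(\Psi)^{\rm hi}\|_{L^2}\lesssim\|\mathrm f(\Psi)-\mathrm f(\Psi^{\rm lo})\|_{L^2}+\lambda^{-N}\|\nabla^N\mathrm f(\Psi^{\rm lo})\|_{L^2}\lesssim\|\Psi^{\rm hi}\|_{L^2}+\lambda^{-N}\|\Psi^{\rm lo}\|_{H^N}.$$

Therefore

$$\|\mathrm f^{\rm hi}\|_{L^2}+\lambda^{-1}\|(\nabla U,\partial g)^{\rm hi}\|_{L^2}+\lambda^{-2}\|(\nabla\partial g)^{\rm hi}\|_{L^2}\lesssim e_\lambda.\tag{4.3}$$

By the Fourier supports, $[P_\lambda,\mathrm f]\varphi=[P_\lambda,\mathrm f]\varphi^{\rm hi}+P_\lambda(\mathrm f^{\rm hi}\varphi^{\rm lo})$. Hence

$$\|[P_\lambda,\mathrm f]\varphi\|_{L^2}\lesssim\lambda^{-1}b\,\|\varphi^{\rm hi}\|_{L^2}+e_\lambda\|\varphi^{\rm lo}\|_{L^\infty}.$$

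Together with (4.3) and $\|(\nabla\partial g)^{\rm lo}\|_{L^\infty}\lesssim\lambda b$, this bounds the first two terms of (4.2).

In the last term of (4.2), $P_\lambda$ annihilates any product of at most three low-frequency factors. In each remaining product, we bound one high-frequency factor by (4.3) and the others in $L^\infty$.

For $\lambda<16$, use the equations directly, writing $a^{j\alpha}\partial_j\partial_\alpha g=\partial_j(a^{j\alpha}\partial_\alpha g)+O(b^2)$. ∎

For $\lambda\ge16$ and $m\in\{0,\pm1,\pm2\}$, define

$$Y_{\lambda,m}:=\mathrm{Op}(\chi)\mathrm{Op}(\chi\Pi_m)Y_\lambda,\qquad Y'_{\lambda,m}:=\mathrm{Op}(\chi)\mathrm{Op}(\chi\tau_m\Pi_m)Y_\lambda.$$

These functions have frequency comparable to $\lambda$ and $L^2$ norm $O(y_\lambda)$. Since $\sum_m\Pi_m=I$, we have

$$Y_\lambda=\sum_mY_{\lambda,m},\qquad y_\lambda^2\approx\sum_m\|Y_{\lambda,m}\|_{L^2}^2.\tag{4.4}$$

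**Lemma 4.3 (Equations for the modes).** *Let $\equiv$ denote equality up to a term of $L^2$ norm $O(b^2e_\lambda)$. Then*

$$\partial_tY_{\lambda,m}\equiv i\lambda\,\mathrm{Op}(\chi\tau_m)Y_{\lambda,m}\equiv i\lambda Y'_{\lambda,m}.\tag{4.5}$$

*For $m\neq0$, take the coefficients (2.5) from $g$ if $|m|=2$ and from $h$ if $|m|=1$. Then*

$$\partial_tY'_{\lambda,m}\equiv a^{j0}\partial_jY'_{\lambda,m}+(i\lambda)^{-1}a^{jl}\partial_j\partial_lY_{\lambda,m}.\tag{4.6}$$

*For $m=0$,*

$$\|Y_{\lambda,0}\|_{L^\infty}\lesssim\lambda^{-1}\|P_\lambda Z\|_{L^\infty}.\tag{4.7}$$

*Proof of Lemma 4.3.* We use Lemmas 4.1–4.2, the identity $\Pi_m\mathbb A=\tau_m\Pi_m$, and the fact that $\chi(\xi/\lambda)=1$ on the Fourier support of $Y_\lambda$. Each of the three expressions in (4.5) is then $\equiv i\lambda\,\mathrm{Op}(\chi\tau_m\Pi_m)Y_\lambda$.

For $m\neq0$ we have $\tau_m^2=a^{j0}\xi_j\tau_m+a^{jl}\xi_j\xi_l$. Hence both sides of (4.6) are $\equiv i\lambda\,\mathrm{Op}(\chi\tau_m^2\Pi_m)Y_\lambda$.

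Finally, $\mathfrak z$ does not depend on $\Psi$. Thus (2.8) gives the exact identity

$$Y_{\lambda,0}=(i\lambda)^{-1}\mathrm{Op}(\chi)\,\mathrm{Op}(\chi|\xi|^{-2}\Pi_0\mathfrak z^*)P_\lambda Z,$$

which implies (4.7). ∎

## 5. Energy Estimates on Constant-time Hypersurfaces

**Proposition 5.1.** *Under (3.3), for every admissible weight and every $t\in[0,T_*]$,*

$$\|\varpi_\lambda y_\lambda(t)\|_{\ell^2}\lesssim1+\|\varpi_\lambda y_\lambda(0)\|_{\ell^2}.\tag{5.1}$$

*Moreover,*

$$\|\Psi[t]\|_{\mathcal X^s}+\|Z(t)\|_{C^\delta}\lesssim1.\tag{5.2}$$

*Proof of Proposition 5.1.* Since $\tau_m$ is real, (4.5) and the adjoint estimate in Lemma 4.1 give

$$\frac d{dt}\|Y_{\lambda,m}\|_{L^2}^2\lesssim b^2e_\lambda y_\lambda.$$

Set

$$E:=1+\sum_{\lambda<16}\varpi_\lambda^2y_\lambda^2+\sum_{\lambda\ge16}\sum_m\varpi_\lambda^2\|Y_{\lambda,m}\|_{L^2}^2.$$

By (3.2), (4.4) and Lemma 4.2, we have $E'\lesssim b^2E$. Grönwall's inequality and (3.3) prove (5.1). The choice $\varpi_\lambda=\lambda^s$ bounds the $\mathcal X^s$ norm.

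By (3.3), the flow of $v$ is uniformly bi-Lipschitz. Also $\|\mathrm f(\Psi)\nabla\Psi\|_{C^\delta}\lesssim b_\delta^2$. Integrating (2.2) along the flow gives

$$\|Z(t)\|_{C^\delta}\lesssim\|Z(0)\|_{C^\delta}+\int_0^tb_\delta^2\,\|Z\|_{C^\delta}\,dt'.$$

A second application of Grönwall's inequality completes the proof. ∎

## 6. Strichartz Estimates and Improvement of the Bootstrap Assumptions

### 6.1 Frequency-Localized Strichartz Estimates

We use Tataru's theorem, rescaled to an interval $I$ with $|I|\le1$.

**Theorem 6.1** ([T, Theorem 1.1]). *Let $2<q<\infty$ and $\frac1q+\frac1r=\frac12$. Let the coefficients $a=(a^{j\alpha})$ be bounded on $I\times\mathbb R^3$, with $a^{jl}+\frac14a^{j0}a^{l0}$ uniformly positive and*

$$\|\partial a\|_{L^1_IL^\infty}+|I|\,\|\partial^2a\|_{L^1_IL^\infty}\lesssim1.$$

*Then*

$$\||\nabla|^{1-2/q}\varphi\|_{L^q_IL^r}\lesssim\|\partial\varphi\|_{L^\infty_IL^2}+\|(\partial_t^2-a^{j\alpha}\partial_j\partial_\alpha)\varphi\|_{L^1_IL^2}.$$

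By a partition of unity and the energy inequality, homogeneous solutions on $I\times\mathbb T^3$ therefore satisfy

$$\|\langle\nabla\rangle^{1-2/q}\varphi\|_{L^q_IL^r}\lesssim\|(\varphi,\partial_t\varphi)(t_0)\|_{H^1\times L^2},\qquad t_0\in I.\tag{6.1}$$

The next lemma follows the subdivision argument of [T]. It does not require $\Psi$ to be smooth.

**Lemma 6.2.** *Suppose that $\Psi\in\mathcal K$ and $\int_Ib\,dt\le1$. Let $a$ be the coefficients (2.5) of $g$ or of $h$. Suppose that $\varphi,\varphi'$ have frequency comparable to $\lambda$ and solve*

$$\partial_t\varphi=i\lambda\varphi'+G_1,\qquad\partial_t\varphi'=a^{j0}\partial_j\varphi'+(i\lambda)^{-1}a^{jl}\partial_j\partial_l\varphi+G_2.$$

*Then, for any $q,r$ as in Theorem 6.1,*

$$\|\varphi\|_{L^q_IL^r}\lesssim\lambda^{\frac7{3q}}\mathcal E,\qquad\mathcal E:=\|(\varphi,\varphi')\|_{L^\infty_IL^2}+\|(G_1,G_2)\|_{L^1_IL^2}.$$

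*Proof of Lemma 6.2.* Extend the coefficients in time by repeated even reflection. Mollify $a^{j0}$ and $a^{jl}+\frac14a^{j0}a^{l0}$ in $(t,x)$ at scale $\lambda^{-2/3}$, using a nonnegative kernel. The resulting coefficients $\tilde a$ retain boundedness and positivity. In the norm of $L^1_IL^\infty$, they satisfy

$$\|a-\tilde a\|\lesssim\lambda^{-2/3},\qquad\|\partial\tilde a\|\lesssim1,\qquad\|\partial^2\tilde a\|\lesssim\lambda^{2/3}.$$

Thus $(\varphi,\varphi')$ solves the system with coefficients $\tilde a$ and a source $\tilde G=(G_1,\tilde G_2)$ satisfying $\|\tilde G\|_{L^1_IL^2}\lesssim\lambda^{1/3}\mathcal E$.

Divide $I$ into $O(\lambda^{1/3})$ intervals $I'$ such that

$$|I'|\le\lambda^{-1/3},\qquad\|\partial^2\tilde a\|_{L^1_{I'}L^\infty}\le\lambda^{1/3},\qquad\|\tilde G\|_{L^1_{I'}L^2}\le\mathcal E.$$

Estimate (6.1) applies on each $I'$. The pair $(\varphi,i\lambda\varphi')$ solves the first-order form of the wave equation with source $(G_1,i\lambda\tilde G_2)$. Since $G_1$ has frequency comparable to $\lambda$, this source is $O(\lambda\mathcal E)$ in $L^1_{I'}(H^1\times L^2)$. Duhamel's principle gives

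$$\|\varphi\|_{L^q_{I'}L^r}\lesssim\lambda^{2/q}\mathcal E.$$

Summing the $q$-th powers over the intervals proves the lemma. ∎

### 6.2 End of the Bootstrap Argument

**Theorem 6.3 (Improvement of the bootstrap assumptions).** *Under (3.3),*

$$\int_0^{T_*}b_\delta^2\,dt\lesssim T_*^{1-2/q}.$$

*Proof of Theorem 6.3.* By (5.2) and (3.2), we have $y_\lambda\le e_\lambda\lesssim\lambda^{-s}$. For $m\ne0$, apply Lemma 6.2 to (4.5)–(4.6), and then use Bernstein's inequality:

$$\|Y_{\lambda,m}\|_{L^qL^\infty}\lesssim\lambda^{\frac3r+\frac7{3q}-s}=\lambda^{\frac32-\frac2{3q}-s}.$$

By (3.1), these bounds are summable after multiplication by $\lambda^{1+\delta}$.

For $m=0$, (4.7) and (5.2) give $\lambda^{1+\delta}\|Y_{\lambda,0}(t)\|_{L^\infty}\lesssim1$, uniformly in $\lambda$ and $t$. The frequencies $\lambda<16$ are controlled by (5.2).

By (4.4) and the Littlewood–Paley characterization of $C^\delta$, it follows that

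$$\|(\nabla\Psi,\partial_tg)\|_{L^q_tC^\delta}\lesssim1.$$

Since $\|\Psi\|_{C^\delta}\lesssim\|\Psi\|_{H^s}\lesssim1$, equation (2.4) gives the same bound for $\partial_tU$. Hölder's inequality in time finishes the proof. ∎

Under (3.3) we also have $|\Psi(t)-\Psi(0)|\lesssim T_*^{1/2}$. Both assumptions in (3.3) are therefore strictly improved when $T_*\le T$, for some $T>0$ independent of the particular data. The weight $\varpi_\lambda=\lambda^{s+2}$ in (5.1) bounds $(g,\partial g,U)$ in $C^1$, so the smooth solution can be continued. A continuity argument gives the following.

**Corollary 6.4.** *Smooth data as in Theorem 1.1 have a smooth solution on $[0,T]$. It satisfies (1.5), (3.3) and (5.1).*

## 7. Proof of Theorem 1.1

### 7.1 Difference Estimates and Uniqueness

Fix $q_0\in(\frac73,2(s-1))$, which is possible because $s>13/6$. Define $r_0$ by $\frac1{q_0}+\frac1{r_0}=\frac12$. For $I=[t_0,t_1]$, set

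$$\mathcal N_I(\varphi):=\|(\varphi,\partial\varphi)\|_{L^\infty_IL^2}+\|\varphi\|_{L^{q_0}_IL^{r_0}}.$$

In this subsection, constants depend on the $L^\infty_t\mathcal X^s$ norms of the solutions and on a compact subset of $\mathcal R$ containing their values.

**Lemma 7.1.** *Let $\Psi$ belong to the uniqueness class of Theorem 1.1, and suppose that $\|b\|_{L^2(I)}\le1$. If $\varphi,\partial\varphi,\partial^2\varphi\in L^\infty_IL^2$, then*

$$\mathcal N_I(\varphi)\lesssim\|(\varphi,\partial\varphi)(t_0)\|_{L^2}+\|(\partial_t^2-a^{j\alpha}\partial_j\partial_\alpha)\varphi\|_{L^1_IL^2},\tag{7.1}$$

$$\big\||\nabla\partial g||\varphi|+b|\partial\varphi|+b^2|\varphi|\big\|_{L^1_IL^2}\lesssim\|b\|_{L^2(I)}\,\mathcal N_I(\varphi).\tag{7.2}$$

*Proof of Lemma 7.1.* The $L^\infty L^2$ part of (7.1) is the standard energy inequality. Integration by parts in the kernel of $P_\lambda$ gives

$$\|[P_\lambda,a^{j\alpha}]\partial_j\partial_\alpha\varphi\|_{L^2}\lesssim b\|\partial\varphi\|_{L^2}.$$

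For $\lambda>1$, apply Lemma 6.2 to $(P_\lambda\varphi,(i\lambda)^{-1}P_\lambda\partial_t\varphi)$. It bounds $\|P_\lambda\varphi\|_{L^{q_0}L^{r_0}}$ by $\lambda^{7/(3q_0)-1}$ times the right side of (7.1). This is summable, and $P_1\varphi$ is controlled by Bernstein's inequality. Thus (7.1) holds.

Interpolating between $L^2$ and $L^\infty$, and using $q_0<2(s-1)$, we get

$$\|\nabla\partial g\|_{L^{q_0}}\lesssim\sum_\lambda\lambda^{1-2(s-1)/q_0}\,b^{1-2/q_0}\lesssim b.$$

Now (7.2) follows from Hölder's inequality, since $|I|\le1$ and $q_0>2$. ∎

Let $\Psi$ and $\tilde\Psi$ be two solutions in the uniqueness class. Put $\dot\Psi=\Psi-\tilde\Psi$, and let $b$ now be the sum of the two corresponding functions. By (2.3) and $H^1\subset L^4$, we have $\partial^2\dot g\in L^\infty_tL^2$. Subtracting the equations gives

$$|(\partial_t^2-a^{j\alpha}\partial_j\partial_\alpha)\dot g|\lesssim|\nabla\partial\tilde g||\dot g|+b|\partial\dot g|+b^2|\dot\Psi|,$$

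$$|J^\alpha(\Psi)\partial_\alpha\dot U|\lesssim b|\dot\Psi|+|\partial\dot g|.$$

Apply Lemma 7.1 to the first inequality and the symmetric hyperbolic $L^2$ estimate to the second. With $\mathcal D_I:=\mathcal N_I(\dot g)+\|\dot U\|_{L^\infty_IL^2}$, we find

$$\mathcal D_I\lesssim\|\dot\Psi[t_0]\|_{H^1\times L^2\times L^2}+\|b\|_{L^2(I)}\mathcal D_I.$$

Divide $[0,T]$ into finitely many intervals on which the last term can be absorbed. With a constant that also depends on $\|b\|_{L^2(0,T)}$, this yields

$$\sup_{0\le t\le T}\|\dot\Psi[t]\|_{H^1\times L^2\times L^2}\lesssim\|\dot\Psi[0]\|_{H^1\times L^2\times L^2}.\tag{7.3}$$

In particular, uniqueness holds.

### 7.2 Existence and Continuous Dependence

Consider the smooth data $P_{\le\nu}\Psi[0]$. They converge to $\Psi[0]$ in $\mathcal X^s$. Their vorticity and entropy gradient are $P_{\le\nu}Z(0)$, which is bounded in $C^\delta$. After enlarging $M$ and $\mathcal K_0$, Corollary 6.4 gives smooth solutions $\Psi^{(\nu)}$ on a common interval $[0,T]$ for all large $\nu$. By (7.3), they form a Cauchy sequence in $C_t(H^1\times L^2\times L^2)$.

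To control high frequencies, we use a slowly growing weight, as in [KT]. A compact subset of $\mathcal X^s$ has uniformly small dyadic tails. It is therefore bounded in the norm $\|\varpi_\lambda y_\lambda\|_{\ell^2}$ for some admissible weight with $\lambda^{-s}\varpi_\lambda\to\infty$. By (5.1), the solutions $\Psi^{(\nu)}[t]$ have small tails in $\mathcal X^s$, uniformly in $\nu$ and $t$.

Hence the sequence converges in $C_t\mathcal X^s$. The limit solves (2.3)–(2.4), and it inherits (1.5) and (5.1) by Fatou's lemma. The same argument, applied to any $\mathcal X^s$-convergent sequence of data satisfying the hypotheses, proves continuous dependence.

### 7.3 Propagation of the Wave Coordinate Condition

By (2.3), $\partial^2g^{(\nu)}\to\partial^2g$ in $C_tL^2$. Hence $(\Gamma^{(\nu)},\partial\Gamma^{(\nu)})\to(\Gamma,\partial\Gamma)$ in $C_tL^2$. Equation (1.4) is equivalent to

$$\mathrm{Ric}_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}-\mathbf T_{\alpha\beta}=\mathbf D_{(\alpha}\Gamma_{\beta)}-\tfrac12g_{\alpha\beta}\mathbf D^\gamma\Gamma_\gamma.\tag{7.4}$$

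On $\{0\}\times\Omega$ we have $\Gamma=0$, so the component $(\cdot)^0{}_\beta$ of the right side is $\frac12g^{00}\partial_t\Gamma_\beta$. The constraints thus give $\partial_t\Gamma=0$ almost everywhere there.

For each smooth solution $\Psi^{(\nu)}$, the divergence of (7.4) shows that $\varphi=\Gamma^{(\nu)}$ solves

$$\mathbf D^\alpha\mathbf D_\alpha\varphi_\beta+\mathrm{Ric}_\beta{}^\alpha\varphi_\alpha=0.\tag{7.5}$$

By (2.3), $|\partial^2g|\lesssim|\nabla\partial g|+b^2$. Every smooth solution of (7.5) therefore satisfies

$$|(\partial_t^2-a^{j\alpha}\partial_j\partial_\alpha)\varphi|\lesssim|\nabla\partial g||\varphi|+b|\partial\varphi|+b^2|\varphi|.$$

As in Section 7.1, we obtain $\|(\varphi,\partial\varphi)\|_{L^\infty L^2}\lesssim\|(\varphi,\partial\varphi)(0)\|_{L^2}$, uniformly in $\nu$.

Let $\chi_1\in C_c^\infty(\Omega)$, and let $\varphi^{(\nu)}$ solve (7.5) with data $\chi_1(\Gamma^{(\nu)},\partial_t\Gamma^{(\nu)})(0)$. These data tend to zero in $H^1\times L^2$, so $\varphi^{(\nu)}\to0$. By finite speed of propagation, $\varphi^{(\nu)}=\Gamma^{(\nu)}$ wherever $\operatorname{dist}(x,\{\chi_1\ne1\})>Ct$. Hence $\Gamma=0$ there, and (7.4) reduces to (1.1). Exhausting $\Omega$ completes the proof of Theorem 1.1. ∎

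## 8. Proof of Theorem 1.2

We concentrate an incompressible flow at a small scale and compare it with an exact solution. The comparison is a low Mach number argument in the spirit of Klainerman–Majda [KM]. The incompressible flow comes from the following theorem of Luo.

**Theorem 8.1** ([Lu]). *Let $0<s<5/2$ and $\sigma'>0$. There is a divergence-free $\mathsf v_0\in C_c^\infty(\mathbb R^3)$ with $\|\mathsf v_0\|_{H^s}\le\sigma'$ whose smooth incompressible Euler evolution $\mathsf v$ exists on some interval $[0,\bar\tau]$ and satisfies $\|\mathsf v(\bar\tau)\|_{\dot H^s}\ge1/\sigma'$.*

Fix such a flow, with pressure $\mathsf p=(-\Delta)^{-1}\partial_i\partial_j(\mathsf v_i\mathsf v_j)$. Both $\mathsf v$ and $\mathsf p$ lie in $C^1([0,\bar\tau];H^l)$ for all $l$. We let $\lambda\to\infty$ and set

$$\varepsilon:=\lambda^{3/2-s},\qquad\eta:=(\varepsilon\lambda)^{-1}=\lambda^{s-5/2}.$$

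Both tend to zero. In Steps 1–3, constants may depend on $\mathsf v$, but not on $\lambda$.

**Step 1: Initial data.** Regard $\mathsf v_0$ as a function on $\mathbb T_\lambda^3=\mathbb R^3/2\pi\lambda\mathbb Z^3$, and define

$$K_{ij}:=n_*\mathcal H_*\,\Delta^{-1}(\partial_i\mathsf v_{0,j}+\partial_j\mathsf v_{0,i}).$$

This tensor is trace-free, and $\operatorname{div}K=n_*\mathcal H_*\mathsf v_0$. Since $\mathsf v_{0,j}=\partial_l(x_j\mathsf v_{0,l})$, it is bounded in $H^3(\mathbb T^3_\lambda)$ uniformly in $\lambda$.

On $\mathbb T^3$, let $g(0)$ be the Minkowski metric, let $S=S_*$, and put

$$k_{ij}=-\tfrac12\partial_tg_{ij}=-\kappa_*\delta_{ij}+\varepsilon\lambda^{-1}K_{ij}(\lambda x).$$

Determine $\partial_tg_{0\alpha}$ from $\Gamma=0$. The constraints read

$$\mathbf T^{00}=\rho_*-\tfrac12\varepsilon^2\lambda^{-2}|K(\lambda x)|^2,\qquad\mathbf T^{0j}=\varepsilon n_*\mathcal H_*\mathsf v_{0,j}(\lambda x).$$

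Let $V=(p,u_1,u_2,u_3)$. At the rest state, the map $V\mapsto(\mathbf T^{00},\mathbf T^{0j})$ has the invertible derivative $\operatorname{diag}(c^{-2},n_*\mathcal H_*I)$. The constraints therefore determine $V(0)$.

We now pass to the coordinates $(\lambda t,\lambda x)$, keeping the values of the unknowns unchanged. Function norms are taken in $H^3(\mathbb T^3_\lambda)$ unless indicated otherwise. The fluid equations keep their form, and the last term of (2.3) acquires a factor $\lambda^{-2}$. With $\gamma:=g-g_*$, the data satisfy

$$V(0)=V_*(0)+(0,\varepsilon\mathsf v_0)+O(\varepsilon^2),\qquad\gamma(0)=0,\qquad\|\partial\gamma(0)\|\lesssim\varepsilon\lambda^{-2}.\tag{8.1}$$

The background is spatially constant. By rotation invariance, $g_*$ is diagonal with equal spatial entries, and $u_{*j}=0$. For $0\le t\le\bar\tau/\varepsilon$,

$$|\Psi_*(t)-\Psi_*(0)|\lesssim\eta,\qquad|\partial\Psi_*|\lesssim\varepsilon\eta,\qquad|\partial^2\Psi_*|\lesssim\lambda^{-2}.\tag{8.2}$$

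**Step 2: An approximate solution.** Let $\chi_0$ be a cutoff supported in the unit ball and equal to $1$ near the origin. Let $P$ be the Fourier projection on $\mathbb R^3$ onto $|\xi|>\lambda^{-1/2}$. Set

$$\mathsf v^\lambda:=\operatorname{curl}\big[\chi_0(x/\lambda)\operatorname{curl}(-\Delta)^{-1}P\mathsf v\big],\qquad\mathsf p^\lambda:=\chi_0(x/\lambda)\mathsf p.$$

These define functions on $\mathbb T^3_\lambda$, and $\operatorname{div}\mathsf v^\lambda=0$. The term in which the outer curl falls on $\chi_0$ is $O(\lambda^{-1/2})$. Hence $(\mathsf v^\lambda,\mathsf p^\lambda)\to(\mathsf v,\mathsf p)$ in $C^1H^l(\mathbb R^3)$ for every $l$. Define

$$V_{\rm app}(t,x):=V_*(t)+(\varepsilon^2n_*\mathcal H_*\mathsf p^\lambda,\ \varepsilon\mathsf v^\lambda)(\varepsilon t,x).$$

Insert $(g_*,V_{\rm app})$ into (2.6) and subtract the background equations. By (8.2), the terms containing a derivative of the background are $O(\varepsilon^2\eta)$.

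In the first equation, $\partial_ju^j=\varepsilon g_*^{11}\operatorname{div}\mathsf v^\lambda=0$, and the remaining terms are $O(\varepsilon^3)$. The spatial components of the second equation equal

$$\varepsilon^2n_*\mathcal H_*\big(\partial_\tau\mathsf v^\lambda+\mathsf v^\lambda\cdot\nabla\mathsf v^\lambda+\nabla\mathsf p^\lambda\big)+O(\varepsilon^2\eta+\varepsilon^3).$$

The residual is therefore $o(\varepsilon^2)$, uniformly for $t\le\bar\tau/\varepsilon$.

**Step 3: Control of the error.** Let $W=V-V_{\rm app}$ and

$$\mathcal F:=\|W\|+\|\gamma\|+\varepsilon^{-1}\|\partial\gamma\|.$$

By (8.1), $\mathcal F(0)=o(\varepsilon)$. As long as $\mathcal F\le\varepsilon$, the equations and (8.2) give

$$\|\partial(g,V)\|_{L^\infty}+\|\nabla(g,V)\|_{H^2}\lesssim\varepsilon.\tag{8.3}$$

Write (2.7) in the variables $V$ as a symmetric system $\mathcal A^\alpha(g,V)\partial_\alpha V=\mathrm f(g,V)\cdot\partial g$. Subtracting the equations for $V_{\rm app}$ and $g_*$, we get

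$$\|\mathcal A^\alpha(g,V)\partial_\alpha W\|\lesssim\varepsilon(\|W\|+\|\gamma\|)+\|\partial\gamma\|+o(\varepsilon^2),$$

$$\|(\partial_t^2-a^{j\alpha}\partial_j\partial_\alpha)\gamma\|\lesssim\varepsilon\|\partial\gamma\|+\varepsilon\lambda^{-2}.$$

Apply the standard $H^3$ energy estimates to $W$ and $\partial\gamma$. By (8.3), their growth rate is $O(\varepsilon)$. Also $\|\partial_t\gamma\|\le\varepsilon\mathcal F$ and $\lambda^{-2}=o(\varepsilon^2)$. We obtain

$$\mathcal F(t)\lesssim o(\varepsilon)+\int_0^t\big(\varepsilon\mathcal F+o(\varepsilon^2)\big)\,dt'.$$

Grönwall's inequality gives $\mathcal F=o(\varepsilon)$ for $t\le\bar\tau/\varepsilon$. This improves the assumption $\mathcal F\le\varepsilon$. The smooth solution therefore exists on the whole interval, and it solves (1.1) by Section 7.3.

**Step 4: Conclusion.** Return to the original coordinates. A function $\varphi$ on $\mathbb T^3_\lambda$ satisfies

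$$\|\varphi(\lambda\,\cdot)\|_{H^s(\mathbb T^3)}\lesssim\varepsilon^{-1}\|\varphi\|_{H^3(\mathbb T^3_\lambda)}.$$

Thus errors of size $o(\varepsilon)$ become $o(1)$ in $H^s$. The scaling $\varphi\mapsto\varepsilon\varphi(\lambda\,\cdot)$ preserves the $\dot H^s(\mathbb R^3)$ norm, and the rescaled main terms are supported in the unit ball. At the time $t_1=\bar\tau\eta$, we conclude that

$$\|\Psi[0]-\Psi_*[0]\|_{\mathcal X^s}\le C\sigma'+o(1),\qquad\|\vec w(t_1)\|_{H^s}\ge(C\sigma')^{-1}-o(1),$$

with $C$ independent of $\mathsf v$ and $\lambda$. Choosing first $\sigma'$ small and then $\lambda$ large proves Theorem 1.2. ∎
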